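\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bk}{\Bbbk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\frakk}{\mathfrak{k}}
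\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sing}{SS}

\begin{document}

\begin{abstract}
Let $V$ be an $n$-dimensional representation of a connected complex reductive group, identified with its dual by a Hermitian form. We prove that the Fourier transform $\Phi$ gives a Serre duality: for conic complexes which are locally constant along the orbits, with coefficients in any field, $\Ext^i(\calF,\calG)$ is dual to $\Ext^{n-i}(\calG,\Phi\calF)$ as soon as $\calF$ has nilpotent singular support. This condition is automatic when there are finitely many orbits. We deduce a duality which is ``one half'' of Kashiwara's Fourier isomorphism, and a formula for the Fourier transform of local systems on the open orbit of a prehomogeneous vector space. We also prove that cuspidal perverse sheaves on the nilpotent cone are Fourier self-dual, for coefficients of any characteristic.
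\end{abstract}

\title{The Fourier transform as a Serre functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

\subsection{}

Let $H$ be a connected complex reductive group and $V$ a representation of $H$ of dimension $n$. A Hermitian form, invariant under a maximal compact subgroup, identifies $V^*$ with $V$. This identification is antilinear, but it takes orbits to orbits. So the Fourier transform becomes an autoequivalence $\Phi$ of the category of conic constructible complexes on $V$ which are locally constant along the orbits. We normalize $\Phi$ to preserve perverse sheaves.

The main result of this paper (Theorem \ref{thm:serre}) is a functorial isomorphism
\[ \Ext^i(\calF,\calG)^* \ \cong \ \Ext^{n-i}(\calG,\Phi\calF), \]
valid over any field of coefficients, whenever the singular support of $\calF$ lies in the nullcone of $V\oplus V^*$. If $H$ has finitely many orbits on $V$, this holds for all $\calF$, and \emph{$\Phi[n]$ is the Serre functor of the category}. Thus the Fourier transform, which is defined through the linear structure of $V$, is determined up to a shift by the triangulated category alone. For a simple perverse sheaf $\calF$, the sheaf $\Phi\calF$ is the only simple $\calG$ with $\Ext^n(\calF,\calG)\neq 0$.

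\subsection{}

Our starting point is the paper \cite{MR} of Mirkovi\'c and Riche. For subbundles $F_1$, $F_2$ of a vector bundle, their linear Koszul duality is a counterpart for coherent sheaves of Kashiwara's isomorphism between the Borel--Moore homology of $F_1\cap F_2$ and that of $F_1^\perp\cap F_2^\perp$. Both constructions realize the Iwahori--Matsumoto involution of a Hecke algebra (\cite{EM}, \cite{MR2}), and \cite{MR} proposes an extension to the Aubert involution. For the relation between the Aubert involution and the Fourier transform in the unipotent case see \cite{AO}, and for the use of linear Koszul duality on the stack of Langlands parameters see \cite{BMK}.

Now the Aubert involution is a Serre functor on the side of $p$-adic groups (\cite{SS}, \cite{BBK}), and one would like to know why a Serre functor should be a Fourier transform. The comparison in \cite{EM} rests on an explicit presentation of a convolution algebra. Our theorem gives a reason which involves no Hecke algebra. It applies to arbitrary representations and to modular coefficients, where such presentations are in general not available.

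\subsection{}

We give three applications.

The first one concerns equivariant subbundles $F_1$, $F_2$ of trivial bundles with fiber $V$. Kashiwara's isomorphism replaces both bundles by their orthogonals. We show that, under our hypotheses, replacing only \emph{one} of them, by its Hermitian orthogonal, replaces the Borel--Moore homology of the intersection by its \emph{dual} (Theorem \ref{thm:bundles}).

The second one concerns a representation with an open orbit $j:U\hookrightarrow V$. For local systems $L$ on $U$ as in Theorem \ref{thm:prehom} we obtain
\[ \Phi(j_!L) \ \cong \ Rj_*(L\otimes\epsilon)[u], \]
where $u$ is the dimension of the unipotent radical of the generic stabilizer and $\epsilon$ is an orientation local system. For $u=0$ and $L$ a power of a relative invariant, this is the sheaf-theoretic form of Sato's fundamental theorem (see \cite{Gy}). Here the complement of $U$ need not be a hypersurface, and $L$ may have any rank. In particular the formula gives a Fourier symmetry of the local cohomology modules supported on the complement of $U$.

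The third one concerns the modular generalized Springer correspondence. Achar, Henderson, Juteau and Riche proved that the Fourier transform permutes the cuspidal perverse sheaves on the nilpotent cone of a semisimple Lie algebra, and left open whether this permutation is always trivial (\cite[\S 2]{AHJR}). In characteristic zero it is trivial by a theorem of Lusztig \cite{Lu}. We prove that it is trivial for every group and every field (Theorem \ref{thm:nilcone}). The proof uses no classification.

\subsection{}

The paper is organized as follows. Section 1 collects generalities on conic sheaves. Section 2 contains the duality theorem, section 3 a self-duality theorem for cuspidal sheaves on any representation, and section 4 the applications.

The idea of the proof is the following. Up to a common contribution of the origin, the two sides of the duality are the cohomology of one sheaf on $V\times V$, taken over two sets. The first is the diagonal, and the second is the set of pairs $(x,y)$ which form an acute angle. We let the angle shrink to $0$. The cohomology can change only at a great circle which is orthogonal to the orbits at two of its points. A short computation shows that such a circle produces a closed $H$-orbit in the singular support of $\calF$, away from the origin, and this is excluded by nilpotency. For cuspidal sheaves we also let the Hermitian form vary in the symmetric space of $H$. Cuspidality implies that the sphere at infinity contributes nothing.

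\subsection{}

Several ingredients have precedents. Serre functors on constructible sheaves were described through intertwining functors on flag varieties in \cite{BBM}, through the pseudo-identity functor on stacks with finitely many points in \cite{GY}, and through a ``wrapping'' operation, for sheaves with prescribed singular support, in \cite{KL}. In the language of \cite{KL}, the point of our proof is that on a representation the wrapping can be carried out explicitly, as a quarter turn in $V\times V$. The computation mentioned above expresses the rotation of the hyperk\"ahler moment map \cite{HKLR}. The method of section 3, where a compactification produces boundary terms given by parabolic restriction, is inspired by \cite{BBK} and \cite{YD}.

All $\Ext$ groups below are taken in the ordinary, non-equivariant, derived category. We do not prove an analogue of the duality for coherent sheaves.

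\section{Generalities on conic sheaves}

We fix a field $\bk$ of coefficients. Our reference for sheaf theory is \cite{KS}.

\subsection{Definitions} \label{ss:definitions}

Let $V$ be an oriented Euclidean space. We denote by $\calD(V)$ the bounded derived category of complexes on $V$ which are constructible for a semialgebraic stratification and \emph{conic}, \emph{i.e.}\ have locally constant cohomology along the open rays. We denote Verdier duality by $\D$. The scalar product identifies $T^*V$ with $V\times V$, and $\sing(\calF)\subset V\times V$ is the singular support of $\calF$. We use the following standard facts.

\begin{enumerate}
\item[(a)] For $\calF$ in $\calD(V)$, the morphisms $\RG(V,\calF)\to\calF_0$ and $\RG_{\{0\}}(V,\calF)\to\RG_c(V,\calF)$ are isomorphisms (\cite[3.7.5]{KS}).
\item[(b)] A complex on $\R^a\times Y$ whose cohomology is locally constant on each $\R^a\times\{y\}$ is functorially isomorphic to the inverse image of its restriction to $\{0\}\times Y$. It has the same cohomology as this restriction (\cite[2.7.8]{KS}).
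\item[(c)] Singular support commutes with inverse image under a submersion. A complex has locally constant cohomology along the fibers of a submersion iff its singular support is orthogonal to these fibers (\cite[5.4.5]{KS}). Moreover $\sing(\calF\boxtimes\calG)\subset\sing(\calF)\times\sing(\calG)$, and $\sing(\D\calF)$ is the image of $\sing(\calF)$ under $(x,\xi)\mapsto(x,-\xi)$.
\item[(d)] Let $\calM$ be a complex on a compact manifold and $\varphi$ a smooth function. If $d\varphi(z)\notin\sing(\calM)$ whenever $a\leq\varphi(z)<b$, then $\RG(\{\varphi<b\},\calM)\to\RG(\{\varphi<a\},\calM)$ is an isomorphism (\cite[5.4.19]{KS}).
\end{enumerate}

\subsection{Fourier transform} \label{ss:fourier}

We set $W:=V\times V$. We denote by $p,q:W\to V$ the projections, by $\Delta\subset W$ the diagonal, and by $f$ the function $f(x,y)=\lb x,y\rb$. The inverse Fourier--Sato transform is
\begin{equation} \label{eq:fourier}
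\calF^\vee \ := \ Rq_*\RG_{\{f\leq0\}}(p^!\calF) \ \cong \ Rq_!\bigl((p^!\calF)_{\{f\geq0\}}\bigr),
\end{equation}
see \cite[\S 3.7]{KS}. It is an autoequivalence of $\calD(V)$, with square $\mathsf{a}^*[\dim_\R V]$, where $\mathsf{a}(x)=-x$. By \cite[5.5.5]{KS},
\begin{equation} \label{eq:ssfourier}
\sing(\calF^\vee)=\{(-\xi,x)\mid(x,\xi)\in\sing(\calF)\}.
\end{equation}

Suppose that $V$ is a complex vector space of dimension $n$, and that the scalar product is the real part of a Hermitian form. We set
\[ \Phi\calF:=\calF^\vee[-n]. \]
The scalar product identifies the complex dual $V^*$ with $V$ antilinearly, hence in a way which preserves complex subvarieties. So $\Phi$ preserves complex constructibility and is exact for the perverse t-structure (\cite[10.3.18]{KS}).

\subsection{Representations} \label{ss:representations}

{From} now on $H$ is a connected complex reductive group and $V$ is a representation of $H$ of dimension $n$. We fix a maximal compact subgroup $K$, with Cartan involution $\sigma$ and Cartan decomposition $\frakh=\frakk\oplus\frakp$. We take for $\lb\,,\rb$ the real part of a $K$-invariant Hermitian form. Then $\frakk$ acts by skew-symmetric operators and $\frakp$ by symmetric operators. The action of $H$ on $T^*V=W$ is
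\[ g\cdot(x,\xi)=(gx,\sigma(g)\xi). \]
This is the representation $V\oplus V^*$, and $f$ is invariant. We set
\[ \Lambda:=\{(x,\xi)\in W\mid\lb Ax,\xi\rb=0\text{ for all }A\in\frakh\}. \]

\begin{defin}
The category $\calD_{(H)}(V)$ is the full subcategory of $\calD(V)$ formed by the complexes whose cohomology sheaves are locally constant along the $H$-orbits.
\end{defin}

Applying (c) to the action map $H\times V\to V$, we see that $\calF\in\calD(V)$ belongs to $\calD_{(H)}(V)$ iff $\sing(\calF)\subset\Lambda$. Since the image of $\frakh$ in $\mathrm{End}(V)$ is stable under transposition, $\calD_{(H)}(V)$ is stable under $\D$, $\Phi$ and $\Phi^{-1}$.

A vector $w=(x,\xi)$ is called \emph{minimal} if
\begin{equation} \label{eq:minimal}
\lb Ax,x\rb=\lb A\xi,\xi\rb\qquad\text{for all }A\in\frakp.
\end{equation}
By \cite{KN}, this is equivalent to $|gw|\geq|w|$ for all $g\in H$. The closure of any orbit contains a minimal vector, namely any point of least norm. The \emph{nullcone} of $W$ is the set of vectors whose orbit closure contains $0$. It is also the zero set of the invariant polynomials without constant term on $V\oplus V^*$. A closed $H$-stable subset of $W$ lies in the nullcone iff it contains no non-zero minimal vector.

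\begin{defin}
An object $\calF$ of $\calD_{(H)}(V)$ has \emph{nilpotent singular support} if $\sing(\calF)$ lies in the nullcone of $W$.
\end{defin}

For the duality theorem the following weaker condition is enough:
$$\sing(\calF)\text{ contains no minimal vector }(x,\xi)\text{ with }|x|=|\xi|=1.\leqno(*)$$

\subsection{Two classes of examples} \label{ss:examples}

\begin{lem} \label{lem:finite}
If $H$ has finitely many orbits on $V$, then every object of $\calD_{(H)}(V)$ has nilpotent singular support.
\end{lem}

\begin{proof}
Let $(x,\xi)\in\Lambda$ be minimal, and set $\gamma(t)=(\cos t)x+(\sin t)\xi$. For $A\in\frakh$ we have $\lb Ax,\xi\rb=\lb A\xi,x\rb=0$, hence
\[ \lb A\gamma(t),\gamma'(t)\rb=\cos t\,\sin t\,\bigl(\lb A\xi,\xi\rb-\lb Ax,x\rb\bigr)=0. \]
So $\gamma'(t)$ is normal to the orbit of $\gamma(t)$. The orbits are semialgebraic and finite in number, so $\gamma$ maps some open interval into one orbit. On this interval $\gamma'$ is also tangent to the orbit, hence zero. Therefore $x=\xi=0$.
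\end{proof}

In this case the orbits are stable under dilations, so $\calD_{(H)}(V)$ is simply the derived category of complexes constructible for the stratification by orbits.

Next, let $\frakg=\bigoplus_{i\in\Z/m}\frakg_i$ be a graded semisimple Lie algebra with Killing form $\kappa$. We allow $m=1$, which gives the adjoint representation. Let $H$ be the connected subgroup with Lie algebra $\frakg_0$ of a group with Lie algebra $\frakg$, and let $V=\frakg_1$. Choose a compact real form of $\frakg$ whose conjugation $\sigma$ maps $\frakg_i$ to $\frakg_{-i}$. Set $x^*=-\sigma(x)$ and $\lb x,y\rb=\mathrm{Re}\,\kappa(x,y^*)$.

\begin{lem} \label{lem:graded}
In this situation, if $(x,\xi)\in\Lambda$ is minimal, then $x$ and $\xi$ are semisimple. In particular $(*)$ holds for every object of $\calD_{(H)}(\frakg_1)$ supported on nilpotent elements.
\end{lem}

\begin{proof}
Set $z=\xi^*$. The hypotheses mean that $[x,z]=0$ and $[x,x^*]+[z,z^*]=0$. The Jacobi identity gives
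\[ \kappa([x,x^*],[z,z^*])=|[x,z^*]|^2-|[x,z]|^2. \]
Hence $-|[x,x^*]|^2=|[x,z^*]|^2$, and $[x,x^*]=[z,z^*]=0$. So $\mathrm{ad}\,x$ and $\mathrm{ad}\,\xi$ are normal operators.
\end{proof}

Further examples are given in \ref{ss:bundles} and \ref{ss:prehom}.

\section{Serre duality}

\subsection{A morphism of functors}

Let $\calF$, $\calG$ be in $\calD(V)$, and set $\calM=\calF\boxtimes\D\calG$. By \cite[3.4.4]{KS} we have $\calM\cong R\mathcal{H}om(q^{-1}\calG,p^!\calF)$. So the first formula in \eqref{eq:fourier} gives
\[ \RHom(\calG,\calF^\vee)\cong\RG_{\{f\leq0\}}(W,\calM). \]
On the other hand, Verdier duality and (a) give
\[ \RHom(\calF,\calG)^*\cong\RG_c(V,\calF\otimes\D\calG)\cong\RG_{\{0\}}(\Delta,\calM|_\Delta). \]
Since $\Delta\cap\{f\leq0\}=\{0\}$, restriction to $\Delta$ defines a morphism
\[ \theta_{\calF,\calG}:\ \RHom(\calG,\calF^\vee)\to\RHom(\calF,\calG)^*, \]
functorial in $\calF$ and $\calG$.

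\subsection{Shrinking the angle}

\begin{prop} \label{prop:angle}
Let $\calF$, $\calG'$ be in $\calD_{(H)}(V)$, and assume that $\calF$ satisfies $(*)$. Then, for $\calM=\calF\boxtimes\calG'$, the restriction morphism
\[ \RG(\{f>0\},\calM)\to\RG(\Delta\smallsetminus\{0\},\calM) \]
is an isomorphism.
\end{prop}

\begin{proof}
Let $S\subset V$ be the unit sphere, and consider the function $\varphi=1-f$ on $S\times S$. It is non-negative, and vanishes exactly on the diagonal. The set $\{f>0\}\subset W$ is the product of $(\R_{>0})^2$ with $\{\varphi<1\}$. By (b), we have to prove that
\[ \RG(\{\varphi<1\},\calM)\to\RG(\{\varphi=0\},\calM) \]
is an isomorphism. The cohomology of the compact set $\{\varphi=0\}$ is the inductive limit of that of its neighborhoods $\{\varphi<a\}$. By (d), it is therefore enough to check that $d\varphi\notin\sing(\calM|_{S\times S})$ at each point $(x,y)$ where $c:=\lb x,y\rb$ lies in $(0,1)$.

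Identify $T^*_xS$ with the orthogonal of $x$. By (c), $\sing(\calF|_S)$ is then the set of $(x,\xi)\in\sing(\calF)$ with $|x|=1$, and similarly for $\calG'$. We have $d\varphi(x,y)=(\xi,\eta)$, where
\[ \xi=cx-y,\qquad\eta=cy-x. \]
Assume that $(x,\xi)\in\sing(\calF)$ and $(y,\eta)\in\sing(\calG')$. Both pairs lie in $\Lambda$. For $A\in\frakp$, which is symmetric, this gives
\[ c\lb Ax,x\rb=\lb Ax,y\rb=c\lb Ay,y\rb. \]
As $c\neq0$, we get $\lb Ay,y\rb=\lb Ax,x\rb$, and then
\[ \lb A\xi,\xi\rb=c^2\lb Ax,x\rb-2c\lb Ax,y\rb+\lb Ay,y\rb=(1-c^2)\lb Ax,x\rb. \]
Since $|\xi|^2=1-c^2\neq0$, the pair $(x,\xi/|\xi|)\in\sing(\calF)$ satisfies \eqref{eq:minimal}. This contradicts $(*)$.
\end{proof}

\subsection{The duality theorem}

\begin{thm} \label{thm:serre}
Let $\calF$, $\calG$ be in $\calD_{(H)}(V)$. Assume that $\calF$ has nilpotent singular support, or more generally that it satisfies $(*)$. Then $\theta_{\calF,\calG}$ is an isomorphism. Hence there are functorial isomorphisms
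\[ \Ext^i(\calF,\calG)^*\ \cong\ \Ext^{n-i}(\calG,\Phi\calF),\qquad i\in\Z. \]
\end{thm}

\begin{proof}
Let $\calM=\calF\boxtimes\D\calG$. Restriction to $\Delta$ maps the distinguished triangle
\[ \RG_{\{f\leq0\}}(W,\calM)\to\RG(W,\calM)\to\RG(\{f>0\},\calM)\xrightarrow{+1} \]
to the distinguished triangle
\[ \RG_{\{0\}}(\Delta,\calM|_\Delta)\to\RG(\Delta,\calM)\to\RG(\Delta\smallsetminus\{0\},\calM)\xrightarrow{+1}. \]
By (a), both middle terms are the stalk $\calM_0$. On the third terms the morphism is invertible by Proposition \ref{prop:angle}. So it is invertible on the first terms.
\end{proof}

With Lemma \ref{lem:finite} we obtain:

\begin{cor}
If $H$ has finitely many orbits on $V$, then $\Phi[n]$ is a Serre functor for the derived category of complexes constructible along the orbits. Its square is $\mathsf{a}^*[2n]$.
\end{cor}

\begin{remark}
(i) The hypothesis cannot be dropped. Let $H=\C^\times$ act on $\C^2$ by dilations, and let $\ell$, $\ell'$ be distinct non-orthogonal lines. Then $\RHom(\bk_\ell,\bk_{\ell'})^*=\bk[2]$. But $\bk_\ell^\vee$ is the constant sheaf on the line orthogonal to $\ell$, shifted by $2$, so that $\RHom(\bk_{\ell'},\bk_\ell^\vee)=\bk$.

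(ii) The complex structure plays no role in the proof. Let $\frakp$ be any space of symmetric operators on a Euclidean space $V$. Then $\theta_{\calF,\calG}$ is an isomorphism provided the functions $\lb Ax,\xi\rb$, $A\in\frakp$, vanish on $\sing(\calF)$ and $\sing(\calG)$, and $\calF$ satisfies $(*)$. This covers representations of real reductive groups.
\end{remark}

\subsection{Perverse sheaves}

\begin{cor}
Let $\calF$, $\calG$ be perverse sheaves in $\calD_{(H)}(V)$, with $\calF$ satisfying $(*)$.

$\mathrm{(i)}$ We have $\Ext^i(\calF,\calG)=0$ for $i>n$.

$\mathrm{(ii)}$ If $\calF$ and $\calG$ are simple, then $\Ext^n(\calF,\calG)\neq0$ iff $\calG\cong\Phi\calF$.

$\mathrm{(iii)}$ If $\Phi\calF\cong\calF$, then $\Ext^*(\calF,\calF)$ is a graded Frobenius algebra, with a non-degenerate trace in degree $n$.
\end{cor}

\begin{proof}
Since $\Phi\calF$ is perverse, $\Ext^{n-i}(\calG,\Phi\calF)$ vanishes for $i>n$. For $i=n$ it is $\Hom(\calG,\Phi\calF)$, and $\Phi\calF$ is simple if $\calF$ is. This proves (i) and (ii). By functoriality in $\calG$, the duality is given by composition followed by a linear form on $\Ext^n(\calF,\Phi\calF)$. This proves (iii).
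\end{proof}

For instance, when there are finitely many orbits, (iii) applies to the direct sum of all simple $H$-equivariant perverse sheaves.

\section{Cuspidal sheaves}

In this section we assume that $H$ acts on $V$ with finite kernel, and we set $d=\dim_\C H=\dim_\R\frakp$.

\subsection{Notation and definitions} \label{ss:cuspidal}

For $\lambda\in\frakp$, let $V^{\leq0}_\lambda$, $V^0_\lambda$, $V^{\geq0}_\lambda$ be the sums of the eigenspaces of $\lambda$ for the non-positive, zero and non-negative eigenvalues. Let $\pi_\lambda:V_\lambda^{\leq0}\to V^0_\lambda$ be the projection, and set
\[ \Res_\lambda\calF:=R(\pi_\lambda)_!\bigl(\calF|_{V_\lambda^{\leq0}}\bigr). \]

\begin{defin}
An object $\calF$ of $\calD_{(H)}(V)$ is \emph{cuspidal} if $\Res_\lambda\calF=0$ for every non-zero $\lambda\in\frakp$.
\end{defin}

We will need an invariant substitute for the norm on $W$. Let $P_1,\dots,P_r$ be homogeneous generators of positive degree of $\C[V\oplus V^*]^H$, and set
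\[ \nu:=C\sum_i|P_i|^{2/\deg P_i}. \]
This function is continuous, semialgebraic, $H$-invariant and homogeneous of degree $2$. Its zero set is the nullcone, so it is positive on the compact set of minimal vectors of norm $1$. We choose $C>0$ such that $\nu(w)\geq|w|^2$ for all minimal $w$. Since each orbit closure contains a minimal vector, we have
\begin{equation} \label{eq:inf}
\inf_{g\in H}|gw|^2\leq\nu(w)\qquad\text{for all }w\in W.
\end{equation}

Set $Z:=\{f\geq0\}\subset W$. For a continuous $H$-invariant function $h\geq\nu$ on $Z$, set
\[ Z_h:=\{w\in Z\mid|w|^2\leq h(w)\}. \]
The points of $\Delta$ are minimal, so $\Delta\subset Z_\nu\subset Z_h$.

\subsection{Reminder on the symmetric space}

The space $\calX=K\backslash H$ is a simply connected manifold of non-positive curvature, whose geodesics are the curves $t\mapsto Ke^{t\lambda}g$. The map $A\mapsto Ke^A$ identifies $\frakp$ with $\calX$. Let $\overline{\calX}=\calX\sqcup S(\frakp)$ be the compactification by the sphere at infinity. For any base point, the exponential map identifies it with the radial compactification of the tangent space (\cite[II.8]{BH}). In particular, the closure in $\overline\calX$ of a non-empty convex subset of $\calX$ is star-shaped, hence contractible.

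For $\omega=Kg$ and $w\in W$ we write $|w|_\omega=|gw|$. On any geodesic, $\omega\mapsto|w|_\omega^2$ is a sum of exponentials with non-negative coefficients. So this function is convex. It is bounded on the ray $Ke^{t\lambda}$, $t\geq0$, iff $w$ belongs to
\[ W_\lambda:=V_\lambda^{\leq0}\times V_\lambda^{\geq0}. \]
For $h$ as in \ref{ss:cuspidal} we define a subset $\overline\Omega_h=\Omega_h\sqcup\partial\Omega$ of $\overline\calX\times Z$ by
\begin{align*}
\Omega_h&:=\{(\omega,w)\in\calX\times Z\mid|w|^2_\omega\leq h(w)\},\\
\partial\Omega&:=\{(\lambda,w)\in S(\frakp)\times Z\mid w\in W_\lambda\}.
\end{align*}

\begin{lem} \label{lem:acyclic}
The projection $\overline\Omega_h\to Z$ is proper, and its fibers have the cohomology of a point.
\end{lem}

\begin{proof}
For properness we check that $\overline\Omega_h$ is closed. Consider a sequence $(Ke^{t_k\lambda_k},w_k)$ in $\Omega_h$ with $t_k\to\infty$, $\lambda_k\to\lambda$ in $S(\frakp)$, and $w_k\to w$. By convexity,
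\[ |e^{t\lambda_k}w_k|^2\leq\max(|w_k|^2,h(w_k))\qquad\text{for }0\leq t\leq t_k. \]
The same bound holds for all $t\geq0$ if $(\lambda_k,w_k)$ is a sequence in $\partial\Omega$. In both cases $|e^{t\lambda}w|$ is bounded for $t\geq0$, so that $(\lambda,w)\in\partial\Omega$.

Now fix $w\in Z$, and let $B=\{\lambda\in S(\frakp)\mid w\in W_\lambda\}$. For $r>h(w)$, the closed convex set $C_r=\{\omega\in\calX\mid|w|_\omega^2\leq r\}$ is non-empty by \eqref{eq:inf}. We claim that its closure in $\overline\calX$ is $C_r\sqcup B$. One inclusion follows from the argument above. Conversely, let $\lambda\in B$ and $\omega\in C_r$. The ray from $\omega$ to $\lambda$ stays at bounded distance from the ray $Ke^{t\lambda}$, so the norm of $w$ is bounded along it. A bounded convex function on a ray is non-increasing. Hence this ray lies in $C_r$, which proves the claim.

The fiber over $w$ is therefore the decreasing intersection of the compact contractible sets $C_r\sqcup B$, for $r>h(w)$. Its sheaf cohomology is the inductive limit of theirs.
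\end{proof}

\subsection{Two lemmas}

Let $\calF$, $\calG'$ be in $\calD_{(H)}(V)$, and set $\calM=\calF\boxtimes\calG'$. We use the same letter for the inverse image of $\calM$ to $\overline\Omega_h$.

\begin{lem} \label{lem:boundary}
Assume that $\calF$ is cuspidal. Then there is an isomorphism
\[ \RG_c(Z,\calM)\cong\RG_c(Z_h,\calM)[-d], \]
functorial in $\calG'$. Moreover, the restriction $\RG_c(Z_h,\calM)\to\RG_c(Z_\nu,\calM)$ is an isomorphism.
\end{lem}

\begin{proof}
By Lemma \ref{lem:acyclic} and proper base change, $\RG_c(Z,\calM)\cong\RG_c(\overline\Omega_h,\calM)$.

The fiber of $\partial\Omega$ over $\lambda\in S(\frakp)$ is $Z\cap W_\lambda$. On $W_\lambda$ we have $f(x,y)=\lb\pi_\lambda(x),y\rb$. So $Z\cap W_\lambda$ is the inverse image of a closed set under
\[ \pi_\lambda\times\mathrm{Id}:W_\lambda\to V_\lambda^0\times V_\lambda^{\geq0}. \]
The direct image with proper supports of $\calM|_{W_\lambda}$ under this map is $\Res_\lambda\calF\boxtimes\calG'|_{V_\lambda^{\geq0}}=0$. Hence $\RG_c(Z\cap W_\lambda,\calM)=0$ for all $\lambda$, and $\RG_c(\partial\Omega,\calM)=0$. It follows that $\RG_c(\overline\Omega_h,\calM)\cong\RG_c(\Omega_h,\calM)$.

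As $Z$ and $h$ are $H$-invariant, the map $(A,w)\mapsto(Ke^A,e^{-A}w)$ is a homeomorphism from $\frakp\times Z_h$ onto $\Omega_h$. The cohomology of $\calM$ is locally constant along the $H$-orbits in $W$. By (b), its inverse image to $\frakp\times Z_h$ is therefore $\bk_\frakp\boxtimes\calM|_{Z_h}$. This gives the isomorphism.

All these identifications are compatible with restriction to the closed subset $\overline\Omega_\nu\subset\overline\Omega_h$. The last assertion follows.
\end{proof}

\begin{lem} \label{lem:collar}
Assume that $\calF$ has nilpotent singular support. Then there is a function $h$ as in \ref{ss:cuspidal}, depending on $\calF$ and $\calG'$, such that $\RG_c(Z_h,\calM)\to\RG_c(\Delta,\calM)$ is an isomorphism.
\end{lem}

\begin{proof}
We take $h=\max(\nu/\delta,f/\varepsilon)$, where $\delta\in(0,1)$ and $\varepsilon\in(0,\frac12)$ are to be chosen. We have to show that $\RG_c(Z_h\smallsetminus\Delta,\calM)=0$. Let $\Sigma$ be the unit sphere of $W$. On $\Sigma$ we have $f\leq\frac12$, with equality exactly on $\Delta$. So $Z_h\smallsetminus\Delta$ is the product of $\R_{>0}$ with the disjoint union of
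\[ \Sigma_1=\Sigma\cap\{\varepsilon\leq f<\tfrac12\}\quad\text{and}\quad\Sigma_2=\Sigma\cap\{0\leq f<\varepsilon,\ \nu\geq\delta\}. \]
As $\calM$ is conic, it suffices to prove that $\RG_c(\Sigma_i,\calM)=0$ for $i=1,2$.

\emph{First step: the set $\Sigma_1$.} The complex $Rf_*(\calM|_\Sigma)$ on $\R$ is constructible, hence has locally constant cohomology on $(0,2\varepsilon)$ for small $\varepsilon$. For such $\varepsilon$, the first of the two restriction morphisms
\[ \RG(\Sigma\cap\{f>0\},\calM)\to\RG(\Sigma\cap\{f\geq\varepsilon\},\calM)\to\RG(\Sigma\cap\Delta,\calM) \]
is an isomorphism. Their composition is an isomorphism by Proposition \ref{prop:angle} and (b). So the second one is an isomorphism, which means that $\RG_c(\Sigma_1,\calM)=0$.

\emph{Second step: the set $\Sigma_2$.} Let $w=(x,y)$ satisfy $f(w)=0$ and $\nu(w)>0$. Then $(x,-y)$ is not in the nullcone, hence not in $\sing(\calF)$. So the covector $-df(w)=(-y,-x)$ is not in $\sing(\calM)$. By the definition of singular support, $\RG_{\{f\leq0\}}\calM$ has zero stalk at $w$. As $\calM$ is conic, the same holds for $\RG_{\{f\leq0\}}(\calM|_\Sigma)$ if $w\in\Sigma$.

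Let $\calE$ be the direct image of $\calM|_\Sigma$ under the proper semialgebraic map $(f,\nu):\Sigma\to\R^2$, and let $(t,s)$ be the coordinates on $\R^2$. The complex $\calE$ is constructible, with compact support. By proper base change, $\RG_{\{t\leq0\}}\calE$ vanishes on the half-line $\{t=0,\ s>0\}$.

For all but finitely many $\delta$, the complex $\calE$ is constructible near $(0,\delta)$ for the partition into $\{t<0\}$, $\{t=0\}$ and $\{t>0\}$. Fix such a $\delta\in(0,1)$. By (b), near $(0,\delta)$ the complex $\calE$ is the inverse image of a complex on the $t$-axis. Consequently $\RG_{\{t\leq0\}}(\calE_{\{s\geq\delta\}})$ vanishes at $(0,\delta)$. It also vanishes at the other points of the line $\{t=0\}$: near those with $s>\delta$ it agrees with $\RG_{\{t\leq0\}}\calE$, and near those with $s<\delta$ it is zero.

Let $\calE'$ be the direct image of $\calE_{\{s\geq\delta\}}$ to the $t$-axis. We have shown that $(\RG_{\{t\leq0\}}\calE')_0=0$. Since $\calE'$ is constructible, for small $\varepsilon$ this stalk is isomorphic to $\RG_c([0,\varepsilon),\calE')=\RG_c(\Sigma_2,\calM)$.
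\end{proof}

\subsection{Self-duality}

\begin{thm} \label{thm:cuspidal}
Let $\calF$ be a cuspidal object of $\calD_{(H)}(V)$ with nilpotent singular support. Then $\Phi\calF\cong\calF[n-d]$.
\end{thm}

\begin{proof}
Let $\calG$ be in $\calD_{(H)}(V)$, and set $\calM=\calF\boxtimes\D\calG$. Choose $h$ as in Lemma \ref{lem:collar}, and consider the restriction morphisms
\[ \RG_c(Z_h,\calM)\to\RG_c(Z_\nu,\calM)\to\RG_c(\Delta,\calM). \]
The first one is an isomorphism by Lemma \ref{lem:boundary}, and so is the composition. Hence the second one, which does not depend on $h$, is an isomorphism. Using the second formula in \eqref{eq:fourier}, and Lemma \ref{lem:boundary} for the function $\nu$, we obtain isomorphisms
\[ \RG_c(V,\Phi\calF[-n]\otimes\D\calG)\cong\RG_c(Z,\calM)\cong\RG_c(Z_\nu,\calM)[-d]\cong\RG_c(V,\calF[-d]\otimes\D\calG), \]
functorial in $\calG$. Taking duals, we get $\Hom(\Phi\calF[-n],\calG)\cong\Hom(\calF[-d],\calG)$. We conclude by the Yoneda lemma in $\calD_{(H)}(V)$.
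\end{proof}

\section{Applications}

\subsection{Intersections of vector bundles} \label{ss:bundles}

For $i=1,2$, let $X_i$ be a connected smooth projective $H$-variety and $F_i\subset X_i\times V$ an $H$-stable subbundle of rank $r_i$. Let $F_1^\dagger\subset X_1\times V$ be the Hermitian orthogonal of $F_1$. It is the image of $F_1^\perp\subset X_1\times V^*$ under our identification of $V^*$ with $V$. To form intersections we regard all these bundles as subbundles of $X\times V$, where $X=X_1\times X_2$. We write $\calH_*$ for Borel--Moore homology with coefficients in $\bk$.

\begin{thm} \label{thm:bundles}
Assume one of the following conditions:
\begin{enumerate}
\item $H$ has finitely many orbits on $V$;
\item each fiber of $F_1$ is the sum of the eigenspaces of some $\lambda\in\frakp$ for the eigenvalues $\geq c$, for some $c\in\R$.
\end{enumerate}
Then, for $a+b=2(\dim X+r_2)$, there is an isomorphism
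\[ \calH_a(F_1\cap F_2)^*\ \cong\ \calH_b(F_1^\dagger\cap F_2). \]
\end{thm}

\begin{proof}
Let $\calL_1$, $\calL_2$, $\calL_1^\dagger$ be the direct images to $V$ of the constant sheaves on $F_1\subset X_1\times V$, $F_2\subset X_2\times V$ and $F_1^\dagger\subset X_1\times V$. The first two belong to $\calD_{(H)}(V)$.

Let us check that $\calL_1$ satisfies $(*)$. In case (1) this follows from Lemma \ref{lem:finite}. In case (2), let $(x,\xi)\in\sing(\calL_1)$ with $|x|=|\xi|=1$. By the estimate for proper direct images (\cite[5.4.4]{KS}), some fiber of $F_1$ contains $x$ and is orthogonal to $\xi$. For the corresponding $\lambda$ we have $\lb\lambda x,x\rb\geq c>\lb\lambda\xi,\xi\rb$, so $(x,\xi)$ is not minimal.

A closed half-space has no cohomology with compact supports. So the second formula in \eqref{eq:fourier} gives $\calL_1^\vee\cong\calL_1^\dagger[2n-2r_1]$. By adjunction and base change we get
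\begin{align*}
\Ext^i(\calL_1,\calL_2)&\cong\calH_{2\dim X_2+2r_2-i}(F_1\cap F_2),\\
\Ext^{-i}(\calL_2,\calL_1^\vee)&\cong\calH_{2\dim X_1+i}(F_1^\dagger\cap F_2).
\end{align*}
These spaces are dual by Theorem \ref{thm:serre}.
\end{proof}

Condition (2) puts no restriction on $V$. It holds for the Springer and Grothendieck resolutions, and for their analogues attached to a cocharacter of $H$ in any representation.

\subsection{Prehomogeneous vector spaces} \label{ss:prehom}

Assume that $H$ has an open orbit $j:U\hookrightarrow V$. Choose $x\in U$ such that $K_x$ is a maximal compact subgroup of the stabilizer $H_x$, and let $u$ be the dimension of the unipotent radical of $H_x$. The orbit $Y=Kx$ is a compact manifold of real dimension
\[ \dim H-(\dim H_x-u)=n+u. \]
The inclusion $Y\subset U$ is a homotopy equivalence, because $K\subset H$ and $K_x\subset H_x$ are. Let $\epsilon$ be the local system on $U$ which extends the orientation sheaf of $Y$.

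\begin{thm} \label{thm:prehom}
Let $L$ be a local system on $U$. Assume one of the following conditions:
\begin{enumerate}
\item $H$ has finitely many orbits on $V$;
\item $\bk=\C$, and $L$ is the sheaf of horizontal sections of an $H$-invariant regular flat connection on an $H$-equivariant vector bundle $\calL$ on $U$.
\end{enumerate}
Then $\Phi(j_!L)\cong Rj_*(L\otimes\epsilon)[u]$. In particular, for all $i$,
\[ \Phi\bigl({}^pH^{-i}(j_!L[n])\bigr)\ \cong\ {}^pH^{u-i}\bigl(Rj_*(L\otimes\epsilon)[n]\bigr). \]
\end{thm}

Condition (2) covers the equivariant local systems, and their twists by complex powers of relative invariants.

\begin{proof}
The open orbit is stable under dilations, so $j_!L$ and $Rj_*(L\otimes\epsilon)$ belong to $\calD_{(H)}(V)$.

\emph{First step: $j_!L$ has nilpotent singular support.} In case (1) this is Lemma \ref{lem:finite}. Condition (2) is stable under duality, so in this case we may consider $Rj_*L$ instead. By the Riemann--Hilbert correspondence and \cite[11.3.3]{KS}, its singular support is contained in the union of the characteristic varieties of the holonomic modules $M^i=H^i(U,\calL)$ over the Weyl algebra of $V$.

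The group $H$ acts rationally on $M^i$. For an irreducible representation $E$, Frobenius reciprocity gives $\Hom_H(E,M^i)\cong H^i(H_x,E^*\otimes\calL_x)$. This space is finite-dimensional, since we are in characteristic zero. Choose an $H$-stable good filtration of $M^i$, for the filtration of the Weyl algebra by order. Then each isotypic component of $\mathrm{gr}\,M^i$ lives in finitely many degrees. So any invariant polynomial on $V\oplus V^*$ which is homogeneous of positive degree in the second variable acts locally nilpotently on $\mathrm{gr}\,M^i$, and vanishes on the characteristic variety. The invariants of degree $0$ in the second variable are constant, because $U$ is dense. Hence the characteristic variety lies in the nullcone.

\emph{Second step: the isomorphism.} Let $\calG$ be in $\calD_{(H)}(V)$. Its restriction to $U$ has locally constant cohomology, and restriction to $Y$ is fully faithful on such complexes. Poincar\'e duality on $Y$ gives functorial isomorphisms
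\begin{align*}
\RHom(j_!L,\calG)^*&\cong\RHom(L|_Y,\calG|_Y)^*\\
&\cong\RHom(\calG|_Y,(L\otimes\epsilon)|_Y)[n+u]\cong\RHom(\calG,Rj_*(L\otimes\epsilon))[n+u].
\end{align*}
By Theorem \ref{thm:serre}, the left hand side is $\RHom(\calG,\Phi(j_!L))[n]$. We conclude by the Yoneda lemma. The last assertion follows from the exactness of $\Phi$.
\end{proof}

Recall that $L$ is called \emph{clean} if $j_!L\to Rj_*L$ is an isomorphism.

\begin{cor}
In the situation of Theorem \ref{thm:prehom}, assume that $H_x$ is reductive and that $L$ is irreducible. Then $L$ is clean iff the support of $\Phi(\IC(U,L))$ is $V$.
\end{cor}

\begin{proof}
Here $u=0$. The complex $j_!L[n]$ lives in non-positive perverse degrees, and $Rj_*(L\otimes\epsilon)[n]$ in non-negative ones. By the theorem, both are perverse. If $L$ is clean, then $\Phi(\IC(U,L))\cong Rj_*(L\otimes\epsilon)[n]$ has support $V$.

Conversely, assume that $\Phi(\IC(U,L))$ has support $V$. The head of $j_!L[n]$ is $\IC(U,L)$. So $Rj_*(L\otimes\epsilon)[n]$ has a simple head, with support $V$. Its quotient by $\IC(U,L\otimes\epsilon)$ is supported outside $U$, and must therefore vanish. Hence $Rj_*(L\otimes\epsilon)[n]$ and $j_!L[n]$ are simple, and $\Phi(\IC(U,L))\cong\IC(U,L\otimes\epsilon)$. As $\Phi^2\cong\mathsf{a}^*$, the hypothesis also holds for $L\otimes\epsilon$. So $Rj_*L[n]$ is simple as well.
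\end{proof}

\subsection{The nilpotent cone}

First let $V=\frakg_1$ be as in Lemma \ref{lem:graded}, and let $i:\calN\hookrightarrow\frakg_1$ be the inclusion of the nilpotent elements.

\begin{cor}
The functor $\calF\mapsto i^!(i_*\calF)^\vee$ is a Serre functor for the derived category of complexes on $\calN$ constructible along the $H$-orbits.
\end{cor}

\begin{proof}
The orbits in $\calN$ are stable under dilations. By Lemma \ref{lem:graded} and Theorem \ref{thm:serre}, the object $i^!(i_*\calF)^\vee$ represents the functor $\Hom(\calF,-)^*$. By Verdier duality, the functors $\Hom(-,\calF)^*$ are representable too. So our functor is an equivalence.
\end{proof}

For the adjoint representation this is, up to a shift and the twist by $\sigma$, the right adjoint of the functor ``Fourier transform, then restriction to $\calN$''. The latter is the geometric Ringel duality of Achar and Mautner \cite{AM}.

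Finally, let $H=G$ be semisimple and $V=\frakg$. Let $\T$ be the usual Fourier transform of perverse sheaves on $\frakg$, defined with the Killing form. Its kernel is the set $\{\mathrm{Re}\,\kappa(x,z)\leq0\}$, so that $\Phi\cong\sigma^*\circ\T$. A simple $G$-equivariant perverse sheaf on $\calN$ is called cuspidal if its parabolic restrictions to all proper Levi subalgebras vanish. For a non-zero $\lambda\in\frakp$, the functor $\Res_\lambda$ is such a restriction. So these sheaves are cuspidal in the sense of \ref{ss:cuspidal}. We use the following result of \cite[\S 2]{AHJR}: if $\calF$ is cuspidal, then $\T\calF$ is supported on $\calN$.

\begin{lem} \label{lem:sigma}
For every simple $G$-equivariant perverse sheaf $\calF=\IC(O,L)$ on $\calN$, we have $\sigma^*\calF\cong\calF$.
\end{lem}

\begin{proof}
Choose a homomorphism $\mathrm{SL}_2\to G$ which maps $\mathrm{SU}_2$ into $K$, and whose differential maps the standard nilpotent element to some $e\in O$. Let $s\in K$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\tau=\Ad(s)\circ\sigma$ fixes $e$. The centralizer $C$ of the image of $\mathrm{SL}_2$ meets every component of $G_e$. It is $\sigma$-stable, so $C\cap K$ meets every component of $C$. Now $\tau$ is the identity on $C\cap K$. Hence $\tau$ acts trivially on $\pi_0(G_e)$, and $\tau^*L\cong L$. Since $\calF$ is $G$-equivariant, the lemma follows.
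\end{proof}

\begin{thm} \label{thm:nilcone}
Let $G$ be a connected complex semisimple group and $\bk$ any field. Every cuspidal simple $G$-equivariant perverse sheaf $\calF$ on the nilpotent cone, with coefficients in $\bk$, satisfies $\T\calF\cong\calF$.
\end{thm}

\begin{proof}
Both $\calF$ and $\Phi\calF=\sigma^*\T\calF$ are supported on $\calN$. By \eqref{eq:ssfourier}, $\sing(\calF)$ is contained in $\calN\times\calN$. By Lemma \ref{lem:graded}, this closed $G$-stable subset of $\Lambda$ contains no non-zero minimal vector. So $\calF$ has nilpotent singular support. Here $n=d$, and Theorem \ref{thm:cuspidal} gives $\Phi\calF\cong\calF$. Hence $\T\calF\cong\sigma^*\calF\cong\calF$, by Lemma \ref{lem:sigma}.
\end{proof}

\end{document}
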